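# Critical percolation, hitting points of $\mathrm{SLE}_{8/3}(2/3)$ and a closed formula for the monochromatic three-arm exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\xi_3$ be the exponent for three disjoint black arms in critical site percolation on the triangular lattice. Cai recently characterised it as the spectral threshold of a family of integral operators. We prove a closed formula: $\xi_3=(4P^2-1)/12$, where $P$ is the unique root of one explicit equation, made of Legendre elliptic integrals and one integral of an elementary function. We first decompose a cluster according to the points where an interface hits the free boundary. The resulting cascade relation becomes a three-term difference equation. Its spectral curve has genus one, and Abel's theorem gives the formula.

## 1 Introduction

Smirnov's proof of Cardy's formula [Sm01] soon gave arm exponents for critical site percolation on the triangular lattice: $5/48$ for one arm [LSW02], and $(j^2-1)/12$ for $j\ge2$ arms that are not all of one colour [SW01]. Arms of a single colour behave differently. Beffara and Nolin [BN11] proved that $j$ disjoint black paths join a fixed ball to distance $n$ with probability $n^{-\xi_j+o(1)}$. Jacobsen and Zinn-Justin [JZ02] estimated $\xi_3\approx0.77$.

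Nolin, Qian, Sun and Zhuang [NQSZ23] found that $\xi_2=(4p^2-1)/12$, where $p$ is a root of $\sin(4\pi p/3)=p\sin(4\pi/3)$. They asked for explicit values when $j\ge3$, and noted that no formula had been conjectured. Cai [Cai26] then characterised $\xi_3$ as the spectral threshold of a family of positive integral operators, and computed $\xi_3=0.76928375\ldots$

In this paper we obtain a scalar equation for $\xi_3$, as is known for $\xi_2$. To our knowledge, no such equation was known or predicted. We do not treat $j\ge4$.

Our first step resembles a construction of Liu [Liu25]. To study interfaces ending on a free boundary, he samples their hitting points first. Given these points the curves are $\mathrm{SLE}_\kappa(\rho)$ processes, and removing one curve gives a cascade relation. Comparing two decompositions then gives an identity between Coulomb gas integrals. We consider the interface that covers a marked boundary point, and compute one moment of its hitting points in two ways.

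The first reduction of the three-arm problem to a one-dimensional equation, using a two-point boundary observable and Liouville quantum gravity (LQG), is due to Cai. Sections 3 and 4 give a self-contained reduction of the same kind, in the form we need. The main new step is the exact solution in Section 5. It uses the Floquet theory of periodic difference operators [vMM79], in a way inspired by [KS18].

### 1.1 The three-arm exponent

Define $P>0$ by $\xi_3=(4P^2-1)/12$. For $p\in(3/2,7/4]$, put
$$\mu=\cos\frac{2\pi p}{3},\qquad k^2=\frac{4}{8\mu^3-33\mu+2},$$
$$\varphi_1=\pi\Big(p-\frac32\Big),\qquad \varphi_2=\frac\pi4+\frac32\arcsin(1+\mu),\qquad \varphi_3=\arcsin\frac{\sqrt{1-16\mu-8\mu^2}}{\sqrt2\,(1-2\mu)}.$$
Let $F(\varphi)=\int_0^\varphi(1-k^2\sin^2x)^{-1/2}dx$ and $K=F(\pi/2)$. Finally, put
$$b=\sqrt{1-k^2\sin^2\varphi_1},\qquad \varrho(t)=\sqrt{1+k^2\sinh^2t},\qquad \mathcal I=\frac1\pi\int_0^\infty\operatorname{artanh}\Big(\frac b{\varrho(t)}\Big)\frac{dt}{\varrho(t)}.$$

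**Theorem 1.1.** The number $P$ is the unique solution $p\in(3/2,7/4]$ of
$$2F(\varphi_1)+F(\varphi_2)+F(\varphi_3)+\mathcal I=2K.\tag{1.1}$$

Here is a numerical check, which is not used in the proof. Cai's value corresponds to $p=1.5993284$. There $F(\varphi_1)\approx0.312795$, $F(\varphi_2)\approx0.830106$, $F(\varphi_3)\approx0.811500$ and $\mathcal I\approx1.002640$, and both sides of (1.1) are approximately $3.269837$.

### 1.2 Cascade relation and difference equation

Let $\mathbf n$ be the following measure on pairs $(I,\hat\eta)$.

- The arc $I\subset\partial\mathbb D$ has endpoints $w,w'$ with density $|w-w'|^{-2}$.
- Given $I$, the curve $\hat\eta$ is an $\mathrm{SLE}_{8/3}(2/3)$ between $w$ and $w'$, with its force point on the side of $I$.
- We restrict to the event that $0$ lies in the component $\Omega$ of $\mathbb D\setminus\hat\eta$ adjacent to $I^c$.

Let $\mathrm{CR}$ be the conformal radius of $\Omega$ seen from $0$, and let $\Theta/2\pi$ be the harmonic measure of $\hat\eta$. Write $\theta(x,x')$ for the length of the counterclockwise arc from $x$ to $x'$, and $\theta_*=\min(\theta,2\pi-\theta)$.

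**Theorem 1.2.** There are a constant $c_\star>0$ and a continuous function $\phi$ on $(0,2\pi)$, with $\phi(\theta)=\phi(2\pi-\theta)\asymp\theta_*^{1/3}$, such that
$$\phi(\theta(x,x'))=c_\star\int\mathbf 1\{x\in I,\ x'\notin I\}\,\mathrm{CR}^{-\xi_3}\phi(\Theta)\,d\mathbf n.\tag{1.2}$$

Put $s(q)=\sin(2\pi q/3)$ and
$$B(q)=q(q-1)\frac{s(q-\frac12)^2}{s(q)s(q-1)}.$$

**Theorem 1.3.** We have $3/2<P\le7/4$. There is a holomorphic function $M$ on $-\frac12<\operatorname{Re}q<P+\frac12$ with the following properties.

- It is positive on the real axis, $|M(q)|\le M(\operatorname{Re}q)$, and $M(q)=M(P-q)$.
- As $q\downarrow\frac12$, we have $M(q-1)\asymp(q-\frac12)^{-1}$.
- For $\frac12<\operatorname{Re}q<P-\frac12$,
$$B(q)M(q-1)+B(P-q)M(q+1)=2q(P-q)M(q).\tag{1.3}$$

## 2 Preliminaries

### 2.1 Percolation

Hexagons of mesh $\delta$ are black or white, independently and with equal probability. Besides the RSW, FKG and BK inequalities, we use the following facts.

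**(a)** In the limit $\delta\to0$, an arc of $\partial\mathbb D$ of length $\theta$ is joined by a black path to a fixed inner circle with probability $\asymp\theta^{1/3}$ [Sm01].

**(b)** For $j\ge2$, the probability of $j$ arms, not all of one colour, between radii $r<R$ is at most $C_\epsilon(r/R)^{(j^2-1)/12-\epsilon}$. In a half-plane the exponent is $j(j+1)/6$ [SW01, Nol08].

**(c)** Monochromatic arm probabilities are quasi-multiplicative, and $2/3<\xi_3<5/4$ [BN11]. Thus $3/2<P<2$.

**(d)** The interfaces in a Jordan domain, and the crossings of quads, have conformally invariant scaling limits [CN06, SS11, GPS13].

**(e)** By Menger's theorem, three disjoint black paths cross an annulus if and only if every circuit around its hole contains at least three black hexagons.

### 2.2 Quantum disks

Let $\gamma=\sqrt{8/3}$ and $Q=\gamma/2+2/\gamma$. Let $h$ be the Gaussian free field on $\mathbb D$ with covariance $-\log|z-z'|-\log|1-z\bar z'|$, and let $\nu$ be its quantum length measure on $\partial\mathbb D$. Thus $\nu$ is the multiplicative chaos of a field with covariance $\frac43\log\frac1{|x-x'|}$. It has finite moments of every order below $3/2$ [RV14].

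Let $\mathrm{LF}^\alpha$ be the law of $h+\alpha\log\frac1{|z|}+\mathbf c$, where $\mathbf c$ has density $e^{(\alpha-Q)\mathbf c}$ on $\mathbb R$. Its length measure is $\nu_{\mathbf c}=e^{\gamma\mathbf c/2}\nu$. We use three facts about the measure $\mathcal M(W)$ on two-pointed quantum disks of weight $W$.

**(f)** Weld $\mathcal M(W_1)$ to $\mathcal M(W_2)$ along one side, integrating over its length. The result is a constant times $\mathcal M(W_1+W_2)$, decorated by an independent $\mathrm{SLE}_{8/3}(W_1-2;W_2-2)$ [AHS23, Theorem 2.2].

**(g)** The two side lengths of $\mathcal M(\gamma^2/2)$ have density proportional to $(\ell\ell')^{1/2}(\ell^{3/2}+\ell'^{3/2})^{-2}$ [AHS23, Section 7].

**(h)** Mark a point of $\mathcal M(W)$ according to quantum area, map it to $0\in\mathbb D$, and rotate uniformly. For $W=2$ and for $W=\gamma^2+2$, the field is a constant times $\mathrm{LF}^\gamma$. In the first case the two boundary points are sampled from $\nu_{\mathbf c}\otimes\nu_{\mathbf c}$. In the second they are independent of the field, with density $|w-w'|^{-2}$.

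Fact (h) follows from [AHS24, Section 2]. There $\mathcal M(W)$, translated by Lebesgue measure, is identified with the Liouville field on a strip with insertions $\gamma+(2-W)/\gamma$ at both ends. These insertions equal $\gamma$ and $0$ in our two cases. The density $|w-w'|^{-2}$ is the conformal covariance factor of the bulk insertion.

### 2.3 Notation

The constant $C$ may change from line to line. We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants. For a boundary arc $I$, we write $|I|_*=\min(|I|,|I^c|)$.

## 3 Proof of Theorem 1.2

Take a domain $\Omega$ with two marked boundary points and a hole $H\subset\Omega$. Let $\mathcal E(\Omega,H)$ be the event that three disjoint black paths join $H$ to $\partial\Omega$, and that each of the two boundary arcs is joined to $H$ by a black path.

**Lemma 3.1.** Let lattice domains $\Omega_\delta$ converge to a Jordan domain $\Omega$, with their boundaries converging as curves and their marked points converging. Let $\psi:\mathbb D\to\Omega$ be conformal, let $H=\psi(e^{-t}\mathbb D)$, and let $\theta$ be the angle between the preimages of the marked points. Then $\mathbb P[\mathcal E(\Omega_\delta,H)]$ converges to a limit $S_t(\theta)$ depending only on $(t,\theta)$. The probability of three arms converges to a limit $f(t)$.

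*Proof.* First let $\partial\Omega$ be analytic. Let $\mathrm{Cut}_\epsilon$ be the event that some simple loop around $H$, lying within distance $\epsilon$ of $\Omega\setminus H$, consists of at most two white paths and at most two jumps of diameter $\epsilon$. By (e), this event occurs for small $\delta$ whenever there are no three arms.

Suppose that $\mathrm{Cut}_\epsilon$ and three arms both occur. There are two cases.

- An arm comes within $C\epsilon$ of both the loop and the boundary of the annulus. This gives three half-plane arms from scale $\epsilon$ to scale $1$.
- Two arms pass through one jump, at distance $\rho\ge C\epsilon$ from that boundary. This gives six arms, of both colours, from scale $\epsilon$ to $\rho$, and three half-plane arms from $\rho$ to $1$.

The jumps interrupt the white arms in a bounded number of dyadic annuli, which costs only logarithmic factors. By (b), the total probability is at most
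$$\epsilon^{-o(1)}\Big(\epsilon^{-1}\epsilon^2+\sum_{\rho\text{ dyadic}}\rho\,\epsilon^{-2}(\epsilon/\rho)^{35/12}\rho^2\Big),$$
which tends to $0$.

So the three-arm event converges to the complement of $\bigcap_\epsilon\mathrm{Cut}_\epsilon$. This event is determined by the limiting quad crossings. Its probability is conformally invariant and, by the same estimate, continuous in $t$. The connections to the two arcs are ordinary crossing events.

For a general $\Omega$, each of the three events lies between two events of the same type in analytic domains, whose limiting probabilities are arbitrarily close. ∎

By independence, $f(t+t')\le f(t)f(t')$. With (c), this gives $f(t)=e^{-\xi_3t+o(t)}$ and $f(t)\ge e^{-\xi_3t}$. For $t\ge2$ we also have
$$S_t(\theta)\asymp f(t)\theta_*^{1/3},\qquad |S_t(\theta)-S_t(\theta')|\le Cf(t)|\theta-\theta'|^{1/3}.\tag{3.1}$$
For the upper bounds, the three arms inside $e^{-1}\mathbb D$ are independent of an arm outside it, so (a) and (c) apply. For the lower bound, apply FKG with the event that a black circuit in $\mathbb D\setminus e^{-1}\mathbb D$ is joined to both arcs.

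An *interface* is a path of edges between black and white hexagons that starts and ends on $\partial\mathbb D$. Let $I(\eta)$ be the boundary arc on the white side of an interface $\eta$. For a limiting interface, let $\hat\eta$ be its frontier seen from $I^c$. The next lemma is a version of Dubédat's excursion decomposition [Dub06].

**Lemma 3.2.** The intensity measure of macroscopic interfaces converges. The limiting curves touch $\partial\mathbb D$ only at two distinct endpoints. On the event that $\hat\eta$ separates $0$ from $I$, the pair $(I,\hat\eta)$ has intensity $c_\star\mathbf n$ for some $c_\star>0$.

*Proof.* By BK, the number of interfaces of diameter at least $\epsilon$ has exponential tails. The half-plane three-arm exponent exceeds $1$, which excludes further boundary contacts and coinciding endpoints. Convergence and conformal invariance now follow from (d). Möbius invariance forces the endpoint density to be $c_\star|w-w'|^{-2}$.

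Let $A$ be a hull attached to $I^c$. The interfaces of $\mathbb D$ that avoid $A$ are the interfaces of $\mathbb D\setminus A$ with both ends on $\partial\mathbb D$. So, given $w$ and $w'$, the probability of avoiding $A$ is the ratio of the boundary Poisson kernels of $\mathbb D\setminus A$ and $\mathbb D$. This is one-sided restriction with exponent $1$. By [LSW03, Section 8], the frontier is $\mathrm{SLE}_{8/3}(\rho)$ with $(\rho+2)(3\rho+10)/32=1$. Hence $\rho=2/3$. ∎

*Proof of Theorem 1.2.* Fix a large $L$, and fix $\xi'\in(\xi_3,5/4)$. Let $t>L$ and $H=e^{-t}\mathbb D$, and mark $x,x'\in\partial\mathbb D$.

**Step 1: the hitting points.** Call a boundary edge *touched* if a black path joins it to $H$. On $\mathcal E(\mathbb D,H)$, the point $x$ lies in a maximal untouched interval $I$, except with vanishing probability. Since both arcs are touched, $x'\notin I$.

The boundary of the cluster of $H$ joins the two ends of $I$ by a path $\eta$. If $\eta$ enters $e^{L-t}\mathbb D$, there are three black arms and one white arm from that radius. This has probability $O(e^{-\xi't})$. Otherwise $\eta$ is an interface. It has diameter less than $\epsilon$ with probability $O(\epsilon^{1/3})$.

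**Step 2: the cascade.** Fix a possible macroscopic interface $\eta$ that stays away from $H$, has $H$ on its black side, and satisfies $x\in I(\eta)$ and $x'\notin I(\eta)$. Its occurrence fixes only the hexagons adjacent to it. Let $\Omega_\eta$ be the component of the other hexagons that contains $H$. Its boundary consists of the *side*, made of black hexagons adjacent to $\eta$, and the *rest*, which lies on $\partial\mathbb D$.

The path $\eta$ is the one from Step 1 exactly when $H$ is joined to the side. Assume this. We claim that three arms reach $\partial\mathbb D$ if and only if $\mathcal E(\Omega_\eta,H)$ occurs, up to an event of vanishing probability. Here arms ending on the side must end at distinct hexagons, a convention that does not affect Lemma 3.1.

Suppose $\mathcal E(\Omega_\eta,H)$ occurs, and take a circuit around $H$. If it stays in the union of $\Omega_\eta$ and the side, it meets all three arms. If not, it meets the side twice, and it also meets the path from $H$ to the rest. In both cases it has three black hexagons, so (e) applies.

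Conversely, three arms to $\partial\mathbb D$ contain three arms in $\Omega_\eta$. Suppose $H$ is not joined to the rest inside $\Omega_\eta$. Then a white path from the side to the side separates $H$ from the rest. Add the two side hexagons at its ends, and the white hexagons along $\eta$ between them. This gives a circuit around $H$ with two black hexagons, contradicting (e).

The last construction can fail only if the cluster of $H$ in $\Omega_\eta$ approaches a point where the side meets $\partial\mathbb D$. By Lemma 3.2, such points are close to the two ends of $\eta$, so this has vanishing probability. The claim follows.

**Step 3: the scaling limit.** Suppose $\hat\eta$ separates $0$ from $I$ in the limit. Then $\partial\Omega_\eta$ converges to $\partial\Omega$ as a curve, because a fjord would require six arms, or three arms at the boundary (compare [CN06, Section 5]). If instead $0$ lies in a pocket of the limiting interface, every path from $H$ to the rest crosses a vanishing neck. Such interfaces contribute nothing.

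Put $T=-\log\mathrm{CR}$. If $\sigma=t-T\ge L$, Koebe's theorem places $H$ between the conformal images of the discs of radii $\exp(-\sigma\pm Ce^{-\sigma})$. The event $\mathcal E$ is increasing in the hole. Lemmas 3.1 and 3.2 therefore give, in the sense of upper and lower bounds,
$$S_t(\theta(x,x'))=c_\star\int\mathbf 1\{x\in I,\ x'\notin I,\ T\le t-L\}\,S_{t-T+O(e^{T-t})}(\Theta)\,d\mathbf n+O(e^{-\xi't}).\tag{3.2}$$

**Step 4: the eigenfunction.** For $0<\lambda<\xi_3$, put
$$Z_\lambda=\int_L^\infty e^{\lambda t}f(t)\,dt,\qquad \phi_\lambda=Z_\lambda^{-1}\int_L^\infty e^{\lambda t}S_t\,dt.$$
Let $\mathcal T_\lambda$ be the operator on the right of (1.2), with $\lambda$ in place of $\xi_3$. As $\lambda\uparrow\xi_3$ we have $Z_\lambda\to\infty$, while $\int_L^\infty e^{(\lambda-1)t}f(t)\,dt$ stays bounded. So integrating (3.2) against $e^{\lambda t}$ and using (3.1) gives
$$\phi_\lambda=\big(1+O(Z_\lambda^{-1})\big)\mathcal T_\lambda\phi_\lambda+O(Z_\lambda^{-1}).$$

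By (3.1), the functions $\phi_\lambda$ are equicontinuous and uniformly comparable to $\theta_*^{1/3}$. Let $\phi$ be a subsequential limit. Monotone convergence shows that $\mathcal T_{\xi_3}[\theta_*^{1/3}]$ is finite. Dominated convergence then gives $\phi=\mathcal T_{\xi_3}\phi$. ∎

## 4 Proof of Theorem 1.3

Let $\mathcal K(dI)$ be the marginal of $c_\star\mathrm{CR}^{-\xi_3}\phi(\Theta)\,d\mathbf n$. Throughout this section $r=P-q$. Define
$$J(q)=\int\mathbb E\big[\nu(I)^q\nu(I^c)^r\big]\,\mathcal K(dI),$$
$$M(q)=\mathbb E\iint\phi(\theta(x,x'))\,\nu[x,x']^{q-1}\nu[x',x]^{r-1}\,\nu(dx)\nu(dx').$$
Then $M$ is log-convex and $M(q)=M(P-q)$. We will express $J$ through $M$ in two ways.

**Lemma 4.1.** There is $\beta>0$ such that, for $\frac12<q<\frac32$, the following holds in $(0,\infty]$:
$$J(q)=\beta\,\frac{q(q-1)}{s(q)s(q-1)}\,M(q-1).$$

*Proof.* Let $A(\ell,\ell')$ be the density of the side lengths of $\mathcal M(\gamma^2)$. Apply (f) with weights $\gamma^2$ and $2$, and mark a point in the second disk. By (h), the following holds for $\alpha=\gamma$, $\lambda=0$ and every $\Psi\ge0$:
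$$\begin{aligned}&\iint\mathrm{CR}^{-\lambda}\phi(\Theta)\,\Psi\big(\nu_{\mathbf c}(I),\nu_{\mathbf c}(I^c)\big)\,d\mathbf n\,d\mathrm{LF}^\alpha\\&\quad=C\iiint\phi(\theta(x,x'))\int_0^\infty A\big(\nu_{\mathbf c}[x,x'],\ell\big)\Psi\big(\ell,\nu_{\mathbf c}[x',x]\big)\,d\ell\ \nu_{\mathbf c}(dx)\nu_{\mathbf c}(dx')\,d\mathrm{LF}^\alpha.\end{aligned}\tag{4.1}$$

We change $\alpha$ by reweighting, as in [ARS21]. Embed the second disk in $\mathbb D$ with its marked point at $0$. Let $\bar\Phi$ be the average of its field on the circle of radius $1/2$, and weight both sides by $e^{(\alpha-\gamma)\bar\Phi}$.

On the left, $\bar\Phi=(h,\omega)+\gamma\log(2/\mathrm{CR})+\mathbf c+Q\log\mathrm{CR}$, where $\omega$ is harmonic measure from $0$ on the image of that circle. The Gaussian variable $(h,\omega)$ has variance $\log(2/\mathrm{CR})$. It is independent of $h|_{\partial\mathbb D}$, since its covariance with $h(z)$ is $-\log|z|=0$. Integrating it out gives a constant times $e^{(\alpha-\gamma)\mathbf c}\,\mathrm{CR}^{\alpha(Q-\alpha/2)-2}$. The right side is treated in the same way with $\mathrm{CR}=1$.

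So (4.1) holds with $\lambda=2-\alpha(Q-\alpha/2)$. We take $\alpha=Q-\gamma P/2$, for which $\lambda=\xi_3$.

The kernel in (g) maps $\ell^q$ to $\frac{4\pi q}{9s(q)}\ell^{q-1}$ for $|q|<3/2$. By (f), $A$ is a constant times the composition of two such kernels. Hence it maps $\ell^q$ to a constant times $\frac{q(q-1)}{s(q)s(q-1)}\ell^{q-2}$. Now take $\Psi(\ell,\ell')=\ell^q\ell'^{\,r}\mathbf 1\{1<\ell'<2\}$ in (4.1) and integrate over $\mathbf c$. ∎

Put $\zeta(q)=(5q-2q^2)/3$. Then $\zeta(\frac12)=\frac23<\zeta(P)$, and $\zeta\ge1$ on $[1,\frac32]$. Choose $q_0\in(\frac12,1)$ so that $1<r<\frac32$ and $\zeta(q)<\min(\zeta(P),1)$ for all $q\in[\frac12,q_0]$.

**Lemma 4.2.** Uniformly in $q\in[\frac12,q_0]$ and in $I$, we have $\mathbb E[\nu(I)^q\nu(I^c)^r]\le C|I|_*^{\zeta(q)}$. The reverse bound, with another constant, holds when $|I|\le\pi$.

*Proof.* Let $U,V$ be arcs of lengths $u,v$, at distance $\rho\ge C^{-1}\max(u,v)$. Then
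$$\mathbb E[\n u(U)^q\nu(V)^r]\asymp u^{\zeta(q)}v^{\zeta(r)}\rho^{-4qr/3},\tag{4.2}$$
where the first factor inside the expectation is $\nu(U)^q$.

To see this, note that a bounded change of covariance changes the expectation by a bounded factor. Indeed, along Kahane's Gaussian interpolation its derivative is at most a constant times itself. So we may take the field to be $N+N_U+Y_U$ on $U$ and $N+N_V+Y_V$ on $V$, with all five terms independent. Here $N,N_U,N_V$ are Gaussian with variances $\frac43\log\frac1\rho$, $\frac43\log\frac\rho u$ and $\frac43\log\frac\rho v$, up to $O(1)$. The fields $Y_U,Y_V$ are rescaled copies of one log-correlated field. Since $q,r<3/2$, this gives (4.2).

Take Whitney decompositions $\{U\}$ of $I$ and $\{V\}$ of $I^c$. We have $\zeta(q)+\zeta(r)-\frac43qr=\zeta(P)$ and $\zeta(r)\ge\zeta(q)$. So (4.2) is at most
$$T_{UV}=C\min(u,v)^{\zeta(q)}\max(u,v)^{\zeta(P)-\zeta(q)}.$$
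By subadditivity of $x^q$ and Minkowski's inequality, the moment in the lemma is at most $\sum_U(\sum_VT_{UV}^{1/r})^r$. These sums are geometric, and their total is $O(|I|_*^{\zeta(q)})$.

For the lower bound, apply (4.2) to the middle thirds of $I$ and $I^c$. ∎

*Proof of Theorem 1.3.* Equation (1.2) says that $\phi(\theta(x,x'))=\mathcal K\{x\in I,\ x'\notin I\}$. By rotation invariance,
$$\phi(\theta)=\frac1{2\pi}\int\min(\theta_*,|I|_*)\,\mathcal K(dI).$$
Multiply by $\theta^{\zeta(q)-2}$ and integrate over $(0,\pi)$. Since $\phi\asymp\theta_*^{1/3}$, we get $\int|I|_*^{\zeta(q)}d\mathcal K\asymp(q-\frac12)^{-1}$. By Lemma 4.2, for $q\in(\frac12,q_0]$,
$$J(q)\le\frac C{q-1/2},\qquad J(q)+J(P-q)\ge\frac{C^{-1}}{q-1/2}.\tag{4.3}$$

By Lemma 4.1, $M$ is finite just to the right of $-\frac12$. By symmetry and convexity it is finite on $(-\frac12,P+\frac12)$. So it is holomorphic on the corresponding strip, with $|M(q)|\le M(\operatorname{Re}q)$. Lemma 4.1 now shows that $J(P-q)$ stays bounded as $q\downarrow\frac12$. Hence (4.3) gives $M(q-1)\asymp(q-\frac12)^{-1}$.

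For the second expression of $J$, put $\ell=\nu(\partial\mathbb D)$ and $e(u)=u^q(\ell-u)^r$, with $q,r>\frac12$. Then
$$\int_{x\in I}\int_{x'\notin I}e''(\nu[x,x'])\,\nu(dx')\nu(dx)=-e(\nu(I))-e(\nu(I^c)).$$
Integrating against $\mathcal K$ and taking expectations gives
$$q(q-1)M(q-1)-2qrM(q)+r(r-1)M(q+1)=-J(q)-J(r).$$
Fubini's theorem applies because the three terms on the left are finite.

By Lemma 4.1, this is (1.3) with $B(q)$ replaced by $q(q-1)\big(1+\beta/(s(q)s(q-1))\big)$. As $q\downarrow\frac12$, the factor $M(q-1)$ diverges while the other terms stay bounded. So its coefficient vanishes at $\frac12$, which means $\beta=3/4$. Since $s(q)s(q-1)=s(q-\frac12)^2-\frac34$, we obtain (1.3).

The function $B$ has a double zero at $\frac12$. Letting $q\downarrow\frac12$ in (1.3) therefore gives
$$B(P-\tfrac12)M(\tfrac32)=(P-\tfrac12)M(\tfrac12).$$
By symmetry and convexity, $M(\frac32)\ge M(\frac12)$. Also $B(P-\frac12)\ge4(P-\frac12)(P-\frac32)$, because $\frac34<s(P-1)^2\le1$. Hence $P\le7/4$. ∎

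## 5 Proof of Theorem 1.1

Until Lemma 5.6 we take $p=P$. Put
$$a=\frac{P-1}2\in\Big(\frac14,\frac38\Big],\qquad c(z)=\mu-\cos\frac{4\pi z}3,\qquad y=\operatorname{Im}z.$$
For a function $n$ of $z$, write $n_j=n(z+j)$. In particular $c_1=c(z-\frac12)$ and $c_2=c(z+\frac12)$.

**Lemma 5.1.** There is an even meromorphic function $m\not\equiv0$, holomorphic on $|\operatorname{Re}z|\le1$, such that
$$c_2m_1+c_1m_{-1}=2c_0m_0.\tag{5.1}$$
It satisfies $m=o(e^{\pi|y|/3})$ on vertical strips, and $2c_0m_0=c_1m_{-1}$ at $z=a$.

*Proof.* Put $q=P/2+z$ and $N(z)=M(q)/(\Gamma(q)\Gamma(P-q))$. Then (1.3) reads
$$\alpha(z-a)N_1+\alpha(z+a)N_{-1}=2N_0,\qquad \alpha(z)=\frac{s(z)^2}{s(z+1)s(z-1)}.$$
Define
$$m(z)=\frac{s(z-a-1)\,s(z+a+1)}{\cos2\pi z-\cos\pi P}\,N(z).$$
Equation (5.1) follows from
$$2s(z-a)s(z+a+1)=c_2,\quad 2s(z+a)s(z-a-1)=c_1,\quad 2s(z-a+1)s(z+a-1)=c_0.$$

In $|\operatorname{Re}z|\le1$, the denominator has simple zeros at $\pm(a+\frac12)$ and $\pm(a-\frac12)$. The first two are zeros of $N$, and the last two are zeros of the sine factors. Equation (5.1) then extends $m$ to $\mathbb C$. Stirling's formula gives $N=O(|y|^{1-P}e^{\pi|y|})$, and hence the growth bound.

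Finally, $N(z+1)=O((a-z)^{-1})$ as $z\uparrow a$, so $m(z+1)$ stays bounded. Since $c_2=0$ at $z=a$, the last claim follows. ∎

Put $\Pi=c_0c_1c_2$, $\Delta=4c_1c_2-c_0^2$ and $d=\sqrt{-27\mu/4}$. Direct computation gives
$$2\Pi=\sin^22\pi z-\sin^2\pi P,\qquad c_0^3+c_1^3+c_2^3=3\Pi-d^2,\qquad \Delta=3\Big(\mu+\cos\frac{4\pi z}3\Big)^2-3.$$
Call $z$ *special* if $\Pi(z)=0$, that is, if $z\equiv\pm a\pmod{\frac12}$. These zeros are simple, and all poles of $m$ are special. Every solution $n$ of (5.1) satisfies
$$\Pi n_3=c_2\Delta n_1-2c_2^3n_0,\qquad \Pi n_{-3}=c_1\Delta n_{-1}-2c_1^3n_0.\tag{5.2}$$
Adding these gives $n_3+n_{-3}=(X+X^{-1})n_0$, where
$$X=\frac{Y+d}{Y-d},\qquad Y^2=d^2+2\Pi=k^{-2}-\cos^22\pi z.$$

Let $\Sigma$ be the curve of pairs $(z,Y)$, with $z$ taken modulo $1$. We add two points over each of $y=\pm\infty$, which makes $\Sigma$ a torus. Define $\iota(z,Y)=(-z,-Y)$ and $\tau(z,Y)=(z+\frac12,Y)$. Put
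$$G(z,Y)=\Pi\,(m_3-X^{-1}m_0)=\tfrac12\Pi\,(m_3-m_{-3})+dYm_0.$$
Then $G$ solves (5.1), $G_3=XG_0$, and $G\circ\iota=-G$. By (5.2),
$$G=\Delta\,(c_0m_0-c_1m_{-1})+(c_1^3-c_2^3+dY)\,m_0.$$
This formula and its image under $\iota$ show that $G$ is holomorphic on $|\operatorname{Re}z|\le1$.

Where $c_2=0$, we have $\Delta=-c_0^2$ and $d^2=-c_0^3-c_1^3$. So Lemma 5.1 gives
$$G(a,d)=-c_0^2\,(2c_0m_0-c_1m_{-1})=0.\tag{5.3}$$

**Lemma 5.2.** We have $G(z,Y)G(z,-Y)=-\Delta\,\mathcal W$, where $\mathcal W$ is a polynomial of degree exactly $2$ in $\cos2\pi z$. As $y\to+\infty$ in a vertical strip, $G\sim Ce^{-10\pi iz/3}$, with the same constant $C\ne0$ on both sheets.

*Proof.* The Wronskian $c_2(m_0m_4-m_1m_3)$ is $1$-periodic. Let $\mathcal W$ be $\Pi$ times this Wronskian. Apply (5.2) to the solution $n_j=m_0m_{j+3}-m_3m_j$. This gives
$$G(z,Y)G(z,-Y)=\Pi^2(m_0^2-m_3m_{-3})=-\Delta\,\mathcal W.$$

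Since $\Delta\ne0$ at special points, $\mathcal W$ is entire. It is also even, periodic and $o(e^{6\pi|y|})$. So it is a polynomial in $\cos2\pi z$ of some degree $l\le2$.

It is not identically zero. Otherwise $G\equiv0$, and then $2dYm=G(z,Y)-G(z,-Y)\equiv0$. By (5.3), $\mathcal W(a)=0$. Hence $l\ge1$.

Now $Ym=o(e^{7\pi y/3})=o(|\Delta\mathcal W|^{1/2})$. So the ratio of the values of $G$ on the two sheets tends to $1$, and $G\sim Ce^{-i\pi(4/3+l)z}$ on both. Finally $G_3/G_0=X\to1$, which forces $l$ to be even. ∎

Let $D$ be the set of points with $\Delta=0$ and $dY=c_2^3-c_1^3$. Explicitly, for $\varepsilon=\pm1$,
$$\cos\frac{4\pi z}3=\varepsilon-\mu,\qquad Y=\frac{1+4\varepsilon\mu}{2\sqrt{-\mu}}\,\sin\frac{4\pi z}3.$$
At these points $Y\ne0$, $\Pi\ne0$, and the zero of $\Delta$ is simple. Modulo $\iota$ and $z\mapsto z+\frac32$, the set $D$ has two points:

- one has real $z=z_D$, where $2\pi z_D-\frac\pi2=\varphi_2$, and $Y>0$;
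- the other has $z=iy_D$ with $y_D>0$, where $k\cosh2\pi y_D=1/\sin\varphi_3$, and $iY>0$.

**Lemma 5.3.** There is a point $O\in\Sigma$ such that the divisor $E=(a,d)+(-a,-d)+O+\iota O$ has the following properties.

1. Away from special points, $\operatorname{div}G=D+E$.
2. Let $z_*\in\{a,\frac12-a\}$. The order of $G$ at $(z_*+j,\pm d)$ is $E(z_*,\pm d)$ for $j=-2,-1,0$, and $E(z_*,\pm d)\mp1$ for $j=1$.

*Proof.* We have $\Pi X^{\pm1}=(Y\pm d)^2/2$. By (5.2),
$$c_2\Delta\,G_1=(2c_2^3+\Pi X)\,G_0,\qquad c_1\Delta\,G_{-1}=(2c_1^3+\Pi/X)\,G_0.\tag{5.4}$$

At nonspecial points, define $E=\min(\operatorname{ord}G_0,\operatorname{ord}G_1)$. By (5.1) this is $1$-periodic. The first bracket in (5.4) equals $c_0\Delta+c_2^3-c_1^3+dY$. So $G_0/G_1$ has a simple zero at each point of $D$, and no other nonspecial zero. This proves the first property.

Over $z_*$, define $E=\operatorname{ord}G_0$, and extend $E$ by $\iota$. Here $c_2$ has a simple zero. The second bracket equals $2c_1^3$ at $Y=d$ and $-2c_0^3$ at $Y=-d$, so it does not vanish. The first bracket is nonzero at $Y=d$ and has a double zero at $Y=-d$. Together with $G_{-2}=G_1/X$, this proves the second property.

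The divisor $E$ is effective and $\iota$-invariant. By Lemma 5.2, $E$ plus its image under $Y\mapsto-Y$ is the zero divisor of $\mathcal W$, which has degree $8$. So $\deg E=4$. By (5.3), $E$ contains $(a,d)$. Since $\iota$ has no fixed point, $E$ has the stated form. ∎

**Lemma 5.4.** At $O$, either $\sin2\pi z=0$ or $Y=0$.

*Proof.* The coefficients of (5.1) have period $\frac32$. So $G(z+\frac32,Y)$ is a second solution with multiplier $X$, and the ratio $R=G(z+\frac32,Y)/G(z,Y)$ is $1$-periodic. By Lemma 5.2, $R$ is meromorphic on $\Sigma$ and equals $-1$ at the four points at infinity. Also $R\cdot(R\circ\tau)=X$. With Lemma 5.3, this gives
$$\operatorname{div}R=\tau E-E+\sum_{z_*}\big((-z_*,-d)-(-z_*,d)\big).$$

The function $\chi=(Y+\sin2\pi z)/\sqrt{k^{-2}-1}$ has zeros and poles only at infinity. It satisfies $\chi\circ\iota=-\chi$ and $\chi\circ\tau=1/\chi$. Weil reciprocity gives
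$$1=R(\operatorname{div}\chi)=\chi(\operatorname{div}R)=\chi(a,d)^{-4}\chi(O)^{-4}\cdot\chi(a,d)^4.$$
So $\chi(O)^4=1$, which is the claim. ∎

Let $\mathcal L(p)$ denote the left side of (1.1).

**Lemma 5.5.** $\mathcal L(P)$ is an integer multiple of $K$.

*Proof.* Let $u=\int dz/Y$, started from the point with $z=0$ and $Y>0$. Its period lattice is rectangular, with real period $\varpi=2kK/\pi$. Put $U=\operatorname{Re}u$, taken modulo $\varpi$. Then
$$U(z,-Y)=-U(z,Y),\qquad U\circ\iota=U,\qquad U\circ\tau=U+\varpi/2.$$
For real $z$ and $Y>0$, we have $u(z)=\frac k{2\pi}\big(K+F(2\pi z-\frac\pi2)\big)$.

At the point of $D$ over $iy_D$, we have $U=-v$ with $v=\frac k{2\pi}(K-F(\varphi_3))$. This follows by integrating along the imaginary axis and substituting $k\cosh2\pi y=1/\sin x$.

Put $g=G_{-1}G_0G_1$, so that $g(z+1,Y)=Xg(z,Y)$. We consider $g$ on $-\frac34\le\operatorname{Re}z\le\frac14$, that is, on $\Sigma$ cut along the two lifts of $\operatorname{Re}z=\frac14$. The cuts are disjoint arcs. On them $X>0$, and $g$ has no zero or pole, by Lemmas 5.3 and 5.4.

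Choose a homology basis avoiding the cuts. Integrate $u\,d\log g$ around the resulting boundary, as in the proof of Abel's theorem. After an integration by parts along the cuts, we get
$$\sum_{x}\operatorname{ord}_x(g)\,u(x)+\frac1{2\pi i}\int_{\text{cuts}}\log X\,du\equiv0\tag{5.5}$$
modulo periods, with the cuts oriented upwards. On them $k|Y|=\varrho(2\pi y)$, and $kd=b$. So the second term equals $2k\mathcal I/\pi$.

We compute the real part of the sum modulo $\varpi$, using Lemma 5.3.

- The four points at infinity have the same order, and contribute $0$.
- The divisor $3E$ contributes $6u(a)$, since $2U(O)\equiv0$ by Lemma 5.4.
- The three translates of $D$ make up two periods of $D$. They contribute $4u(z_D)-4v$.
- The special points in the strip are $\frac12-a$, $a-\frac12$, $-a$ and $a-1$. The additional orders at $Y=\pm d$ are $\mp1$, $\pm1$, $\pm1$ and $0$ respectively. They contribute $-4u(\frac12-a)-2u(a)\equiv2u(a)$.

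So (5.5) gives
$$\frac{2k\mathcal I}\pi+8u(a)+4u(z_D)-4v\in\varpi\mathbb Z.$$
Since $2\pi a-\frac\pi2=\varphi_1$, the left side equals $\frac{2k}\pi(\mathcal L+2K)$. ∎

**Lemma 5.6.** On $(3/2,7/4]$ we have $K<\mathcal L<3K$, and $\mathcal L-2K$ is strictly increasing.

*Proof.* On this interval $-1<\mu\le-\sqrt3/2$, and $k,\varphi_2,\varphi_3$ increase with $p$. Evaluating at the endpoints gives
$$0.148<k^2<0.158,\qquad \varphi_1\le\frac\pi4,\qquad \frac\pi4<\varphi_2<0.99,\qquad \frac\pi4<\varphi_3<0.88.$$
Hence $b>0.95$, $1.63<K<1.72$, and $K':=\int_0^\infty dt/\varrho<2.4$.

Regard $\mathcal I$ as a function of $\varphi_1$ and $k^2$. Since $\varrho^2-b^2=k^2(\sinh^2t+\sin^2\varphi_1)$, differentiation under the integral gives
$$\frac{\partial\mathcal I}{\partial\varphi_1}=-\frac1b\Big(\frac12-\frac{\varphi_1}\pi\Big),\qquad \frac{\partial\mathcal I}{\partial k^2}\ge-\frac1{2k^2}\Big(\frac{K'}{\pi b}+\mathcal I\Big).\tag{5.6}$$
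Moreover $\operatorname{artanh}(1/\varrho)\le\log\coth(t/2)+\log(1/k)$. So
$$\mathcal I\le\mathcal I|_{\varphi_1=0}\le\frac\pi4+\frac{K'}\pi\log\frac1k<1.52.$$

By convexity, $F(\varphi)\le2K\varphi/\pi$. With (5.6), this gives
$$\mathcal L\le1.52+\frac1{0.95}\int_0^{\pi/4}\Big(\frac32+\frac x\pi\Big)dx+\frac{2K}\pi\cdot1.87<3K.$$
In the other direction, $\mathcal I\ge b/\pi$, so $\mathcal L\ge\frac\pi2+0.3>K$.

Finally, $0\le dk^2/dp\le\frac{5\pi}4k^4<0.63k^2$, and $dK/dk^2\le\frac\pi8(1-k^2)^{-3/2}<0.51$. The function $F$ increases with $k$. So (5.6) gives
$$\frac d{dp}(\mathcal L-2K)\ge\frac{3\pi}2-0.74-0.11>0.\qquad∎$$

*Proof of Theorem 1.1.* By Theorem 1.3, $P\in(3/2,7/4]$. By Lemmas 5.5 and 5.6, $\mathcal L(P)/K$ is an integer strictly between $1$ and $3$. So $P$ solves (1.1). The monotonicity in Lemma 5.6 excludes any other solution in this interval. ∎

## References

[AHS23] M. Ang, N. Holden, X. Sun. Conformal welding of quantum disks. *Electron. J. Probab.* 28 (2023).

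[AHS24] M. Ang, N. Holden, X. Sun. Integrability of SLE via conformal welding of random surfaces. *Comm. Pure Appl. Math.* 77 (2024).

[ARS21] M. Ang, G. Remy, X. Sun. FZZ formula of boundary Liouville CFT via conformal welding. arXiv:2104.09478.

[BN11] V. Beffara, P. Nolin. On monochromatic arm exponents for 2D critical percolation. *Ann. Probab.* 39 (2011).

[Cai26] G. Cai. Monochromatic arm exponents for critical planar percolation. arXiv:2611.05101.

[CN06] F. Camia, C. M. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268 (2006).

[Dub06] J. Dubédat. Excursion decompositions for SLE and Watts' crossing formula. *Probab. Theory Related Fields* 134 (2006).

[GPS13] C. Garban, G. Pete, O. Schramm. Pivotal, cluster and interface measures for critical planar percolation. *J. Amer. Math. Soc.* 26 (2013).

[JZ02] J. L. Jacobsen, P. Zinn-Justin. Monochromatic path crossing exponents and graph connectivity in two-dimensional percolation. *Phys. Rev. E* 66 (2002).

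[KS18] R. Kashaev, S. Sergeev. Spectral equations for the modular oscillator. *Rev. Math. Phys.* 30 (2018).

[Liu25] M. Liu. Critical Ising model, multiple $\mathrm{SLE}_\kappa(\frac{\kappa-6}2,\frac{\kappa-6}2)$ and $\beta$-Jacobi ensemble. arXiv:2504.14595.

[LSW02] G. Lawler, O. Schramm, W. Werner. One-arm exponent for critical 2D percolation. *Electron. J. Probab.* 7 (2002).

[LSW03] G. Lawler, O. Schramm, W. Werner. Conformal restriction: the chordal case. *J. Amer. Math. Soc.* 16 (2003).

[Nol08] P. Nolin. Near-critical percolation in two dimensions. *Electron. J. Probab.* 13 (2008).

[NQSZ23] P. Nolin, W. Qian, X. Sun, Z. Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050.

[RV14] R. Rhodes, V. Vargas. Gaussian multiplicative chaos and applications: a review. *Probab. Surv.* 11 (2014).

[Sm01] S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris* 333 (2001).

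[SS11] O. Schramm, S. Smirnov. On the scaling limits of planar percolation. *Ann. Probab.* 39 (2011).

[SW01] S. Smirnov, W. Werner. Critical exponents for two-dimensional percolation. *Math. Res. Lett.* 8 (2001).

[vMM79] P. van Moerbeke, D. Mumford. The spectrum of difference operators and algebraic curves. *Acta Math.* 143 (1979).
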